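\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dm}{\,d\mathfrak{m}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumptions}[definition]{Assumptions}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Eventual positivity in high dimensions]{Eventual Positivity of the Clamped Biharmonic Heat Semigroup in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a general bounded domain, the leading eigenvalue of the Dirichlet bi-Laplacian may be multiple and its eigenfunctions may change sign, so that only local forms of eventual positivity are available. We prove that these obstructions disappear when the dimension is large. Suppose that the boundary of $\Omega\subseteq\R^n$ is regular at scale $\rho$ and that $\Omega$ has at most the volume of a ball of radius $K\rho$. If $n\ge n_0(K)$, then the leading eigenvalue is simple, its eigenfunction dominates a multiple of the squared distance to the boundary, and the semigroup is uniformly eventually positive. The domain need not be convex, symmetric or close to a ball, and no topological condition is imposed. We also treat plates under tension and the first buckling mode. The main tool is a strong maximum principle, obtained from a blow-up in which the dimension tends to infinity.
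\end{abstract}

\maketitle

\section{Introduction}

A semigroup on a function space is eventually positive if it preserves positivity after an initial period during which signs may change. The theory developed in \cite{DGKa,DGKb,DG} reduces this property, under a smoothing condition, to the simplicity of the leading eigenvalue and the strong positivity of its eigenvectors. One of its main examples is the biharmonic heat equation with clamped boundary conditions on a smooth bounded domain $\Omega\subseteq\R^n$. There the smoothing comes from elliptic regularity, and everything rests on the lowest eigenvalue of
\begin{equation}\label{eq:plate}
 \Delta^2\varphi=\lambda\varphi\ \text{ in }\Omega,\qquad \varphi=|\nabla\varphi|=0\ \text{ on }\partial\Omega .
\end{equation}

In 1950 Szeg\H{o} \cite{Szego} made the hypothesis that the first eigenfunction of \eqref{eq:plate} has a fixed sign, and likewise for the buckling problem. For \eqref{eq:plate} this holds on balls by Boggio's formula \cite{Boggio}, on small perturbations of balls \cite{GrSw,GR}, and on a few other explicit domains \cite{DS}. It fails on annuli with a small hole \cite{CDS}, on squares \cite{Coffman}, and on some smooth convex domains \cite{KKM}; see the survey \cite{Sweers}. Accordingly, eventual positivity of the semigroup has been established near balls \cite{DGKb,DG,Glueck}. This restriction was a motivation for Arora's theory of \emph{locally} eventually positive semigroups \cite{Arora}. On a general smooth domain, that theory gives eventual positivity on compact subsets of a nodal domain, provided that the leading eigenvalue is assumed to be simple. Local results on unbounded domains are in \cite{GG,DGM}.

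We show that, in high dimensions, a bound on the geometry of $\Omega$ suffices for simplicity and for global eventual positivity. Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$. We call a bounded connected open set $\Omega$ with $C^\infty$-boundary \emph{$\rho$-regular} if $d$ is smooth on $\{|d|<\rho\}$ and
\[
 \norm{D^2d}\le\rho^{-1},\qquad \norm{D^3d}\le\rho^{-2}\qquad\text{on }\{|d|<\rho\}.
\]
These are the operator norms of multilinear forms. Every smooth bounded domain is $\rho$-regular for some $\rho>0$.

\begin{theorem}\label{thm:main}
For every $K\ge1$ there exists $n_0$ with the following property. Let $n\ge n_0$ and let $\Omega\subseteq\R^n$ be a $\rho$-regular domain with $|\Omega|\le|B_{K\rho}|$.
\begin{enumerate}[\upshape (i)]
\item The lowest eigenvalue of \eqref{eq:plate} is simple and has an eigenfunction $\varphi\ge cd^2$ with $c>0$.
\item The semigroup generated by $-\Delta^2$ with clamped boundary conditions on $L^2(\Omega)$ is uniformly eventually strongly positive with respect to $d^2$.
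\item Assertion {\upshape(i)} also holds for the clamped buckling problem $\Delta^2\varphi=-\lambda\Delta\varphi$.
\end{enumerate}
\end{theorem}

The constant $K$ is arbitrary, and the volume of $\Omega$ may be $K^n$ times that of $B_\rho$. The theorem covers ellipsoids of any fixed axis ratio, spherical shells, dumbbells, and domains with the homotopy type of any given smooth bounded domain. To our knowledge, it is the first positivity theorem for \eqref{eq:plate} that does not start from an explicitly solvable domain. We neither use nor prove positivity of the Green function. Our argument is by compactness and gives no value for $n_0$. Some restriction on the domain is needed in every dimension (Proposition~\ref{prop:sharp}).

The proof uses the classical factorization $\Delta^2-k^4=(-\Delta+k^2)(-\Delta-k^2)$. The first factor produces a boundary layer of width $1/k$; see \cite{KLM} for its role at high frequencies. Under our hypotheses, already the lowest frequency satisfies $k\gtrsim n/\rho$. The layer is still not a small perturbation, because the mean curvature may also be of order $n/\rho$. We magnify the layer and let $n\to\infty$. The tangential variables then act through the single quantity $|x'|^2/2n$, which becomes a time variable, and the limit is a parabolic system on a half-line whose positive solutions we classify. This yields a strong maximum principle, which carries positivity from hinged to clamped boundary conditions.

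Several ingredients have precedents. Blow-up arguments for the positivity of plates, in a fixed dimension, appear in \cite{GR} and, for a given load under high tension, in \cite{ES}. Parabolic equations arise as high-dimensional limits of elliptic ones in Perelman's work \cite{Perelman}, in \cite{Davey}, and in de Dios Pont's counterexample to the hot spots conjecture \cite{DiosPont}. Positivity under Steklov conditions, which we use to join hinged and clamped plates, was studied in \cite{GaSw}.

\subsection*{Organization of the article}
Section~\ref{sec:prelim} fixes notation and the standing assumptions. Section~\ref{sec:halfline} is devoted to the limit system, and Section~\ref{sec:smp} to the strong maximum principle. Theorem~\ref{thm:main} is proved in a more general form in Section~\ref{sec:sufficient}. Examples follow in Section~\ref{sec:applications}.

\section{Terminology and preliminaries}\label{sec:prelim}

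All functions are real-valued. We write $\partial_d=\nabla d\cdot\nabla$; on $\partial\Omega$ this is the inward normal derivative. The lowest eigenvalue of the Dirichlet Laplacian is denoted by $\lambda_D$.

\subsection*{Eventual positivity}
As in \cite{DGKb}, a semigroup $(e^{tA})_{t\ge0}$ on $L^2(\Omega)$ is \emph{uniformly eventually strongly positive with respect to $d^2$} if there is $t_0\geq 0$ such that, for all $t\ge t_0$ and all non-zero $f\ge0$, we have $e^{tA}f\ge cd^2$ for some $c>0$.

\subsection*{The heat equation on a half-line}
Let $L=\partial_t+\partial_\sigma^2$ be the backward heat operator. Put $k(s,y)=(4\pi s)^{-1/2}e^{-y^2/4s}$ for $s>0$ and $k=0$ for $s\le0$. Primes on $k$ denote derivatives in $y$. Further, let
\[
 P=-2k',\qquad k^D_s(\sigma,y)=k(s,y-\sigma)-k(s,y+\sigma),\qquad S_p(\sigma)=\frac{\sinh p\sigma}{p},
\]
where $S_0(\sigma)=\sigma$. We need three known facts.

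\begin{enumerate}[(F1)]
\item Let $f\ge0$ be continuous on $[0,\infty)^2$ with $Lf=0$ in the interior. By the maximum principle, for $R>0$,
\[
 f(t,\sigma)\ge\int_0^RP(s,\sigma)f(t+s,0)\,ds+\int_0^\infty k^D_R(\sigma,y)f(t+R,y)\,dy .
\]
\item Let $f\ge0$ be continuous on $(0,\infty)\times[0,\infty)$ with $Lf=0$ in the interior and $f(t,0)=0$. Then $f=\int e^{-p^2t}S_p(\sigma)\,d\nu(p)$ for a positive measure $\nu$ on $[0,\infty)$. Indeed, $f(t,|x|)/|x|$ is a non-negative solution of the backward heat equation on $(0,\infty)\times\R^3$. Every such solution is a positive mixture of the functions $e^{\xi\cdot x-|\xi|^2t}$ \cite{Widder,LZ}, and it remains to average over rotations.
\item (Nyman \cite{Nyman}.) Let $f\in L^1(0,\infty)$ be positive almost everywhere, and let its Laplace transform have no zero in $\{\operatorname{Re}z\ge0\}$. Then the right translates of $f$ span a dense subspace of $L^1(0,\infty)$.
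\end{enumerate}

\subsection*{Standing assumptions}
The following setting describes a rescaled eigenfunction. The case $\theta=0$ is the hinged plate and the case $\theta=1$ is the clamped plate.

\begin{assumptions}\label{ass}
Let $K\ge1$ and $\theta\in[0,1]$, and let $a,\mu\ge0$ satisfy $a+\mu=2$.
\begin{enumerate}[(a)]
\item The domain $\Omega\subseteq\R^n$ is $\rho$-regular with $\rho=n/K$.
\item The functions $u,w\in C^\infty(\overline\Omega)$ satisfy $u\not\equiv0$ and
\[
 \Delta u+\mu u=w,\quad \Delta w=aw\ \text{ in }\Omega,\qquad u=0,\quad (1-\theta)w=\theta\,\partial_du\ \text{ on }\partial\Omega .
\]
\item We have $u\ge0$ and $w\ge0$ in $\Omega$, and $w\le u$ in $\{d>2\}$.
\end{enumerate}
\end{assumptions}

\section{A parabolic system on the half-line}\label{sec:halfline}

We begin with the strong maximum principle for the limit problem.

\begin{proposition}\label{prop:liouville}
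Let $\theta\in[0,1]$. Let $U,W$ on $[0,\infty)^2$ and $G$ on $[0,\infty)$ be continuous and non-negative. Suppose that $LU=W$ and $LW=2W$ in $(0,\infty)^2$, that $W\le U$ for $\sigma\ge2$, and that
\[
 W(t,0)=\theta G(t),\qquad \lim_{\sigma\downarrow0}U(t,\sigma)/\sigma=(1-\theta)G(t).
\]
Unless $U=W=0$, we have $G(0)>0$, $U(0,\sigma)>0$ for all $\sigma>0$, and $W(0,2)<U(0,2)$.
\end{proposition}

\begin{proof}
For $b\in\{0,2\}$, write $W_b(t,\sigma)=\theta\int_0^\infty e^{-bs}P(s,\sigma)G(t+s)\,ds$.

\emph{Step 1: $W=W_2$.} The function $V=2U-W$ satisfies $LV=0$, and $V\ge W\ge0$ for $\sigma\ge2$. Applying (F1) on $\{\sigma\ge2\}$ gives
\begin{equation}\label{eq:Vbound}
 \int_0^RP(s,1)W(s,2)\,ds+\int_0^\infty k_R^D(1,y)W(R,2+y)\,dy\le V(0,3)\qquad(R>0).
\end{equation}
By (F1) applied to $e^{-2t}W$, we have $W_2\le W$. Hence $e^{-2t}(W-W_2)$ is a non-negative solution that vanishes at $\sigma=0$. Let $\nu_1$ be its measure from (F2). Since $S_p$ is increasing and
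\[
 \int_0^\infty k_R^D(1,y)S_p(y)\,dy=e^{p^2R}S_p(1)\ge e^{p^2R},
\]
the second term in \eqref{eq:Vbound} is at least $e^{2R}\nu_1([0,\infty))$. Letting $R\to\infty$ shows that $\nu_1=0$.

\emph{Step 2: an equation for $G$.} By Step 1, $W(t,2)\ge c\,\theta\int_{t+1}^{t+2}G$. The first term in \eqref{eq:Vbound} therefore shows that $\theta\int_1^\infty s^{-3/2}G(s)\,ds<\infty$, so $W_0$ is finite. The function
\[
 H:=V+W_0=2U+(W_0-W_2)
\]
is non-negative, satisfies $LH=0$, and vanishes at $\sigma=0$. Let $\nu_0$ be its measure from (F2). We divide by $\sigma$ and let $\sigma\downarrow0$ to obtain, for $t>0$,
\begin{equation}\label{eq:conv}
 \int_{[0,\infty)}G(t+s)\,\Pi(ds)=\int e^{-p^2t}\,d\nu_0(p),\qquad
 \Pi:=2(1-\theta)\delta_0+\theta\,\frac{1-e^{-2s}}{2\sqrt\pi\,s^{3/2}}\,ds .
\end{equation}
The positive measure $\Pi$ is finite. Its Laplace transform
\[
 \widehat\Pi(z)=2(1-\theta)+\theta\big(\sqrt{z+2}-\sqrt z\big)
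\]
has positive real part for $\operatorname{Re}z\ge0$.

Put $d\nu=d\nu_0/\widehat\Pi(p^2)$ and $G_1(t)=\int e^{-p^2t}d\nu(p)$. This is finite for $t>0$, as $1/\widehat\Pi(p^2)\le C(1+p)$, and it also solves \eqref{eq:conv}. Fix $\varepsilon>0$. The right side of \eqref{eq:conv} is bounded for $t\ge\varepsilon$, and $G,G_1\ge0$. Thus both functions have uniformly bounded integrals over unit intervals in $[\varepsilon,\infty)$. Consequently,
\[
 D(t)=\int_0^\infty e^{-s}(G-G_1)(t+s)\,ds
\]
is bounded on $[\varepsilon,\infty)$. With $f=\Pi*e^{-s}$, we have $\int_0^\infty f(s)D(t+s)\,ds=0$ for all $t\ge\varepsilon$. Now (F3) gives $D=0$, and hence $G=G_1$ on $(0,\infty)$.

\emph{Step 3: conclusion.} Let $q=\sqrt{p^2+2}$. Inserting $G=G_1$ into $W=W_2$ and $2U=H-W_0+W_2$ yields
\[
 W=\theta\int e^{-p^2t}e^{-q\sigma}\,d\nu(p),\qquad U=\int e^{-p^2t}U_p(\sigma)\,d\nu(p),
\]
where
\begin{align*}
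 U_p(\sigma)&=(1-\theta)S_p(\sigma)+\tfrac\theta2\big(qS_p(\sigma)-\cosh p\sigma+e^{-q\sigma}\big)\\
 &=(1-\theta)S_p(\sigma)+\theta\int_0^\sigma S_p(\sigma-y)e^{-qy}\,dy
 \ \ge\ (1-\theta)\sigma+\tfrac\theta2\sigma^2e^{-q\sigma}.
\end{align*}
In particular, $U_p(\sigma)>0$ for $\sigma>0$, and $U_p(2)>\theta e^{-2q}$. If $(U,W)\ne0$, then $\nu\ne0$, and the assertions follow by monotone convergence as $t\downarrow0$.
\end{proof}

To pass strict inequalities from the limit back to a finite dimension, we need a boundary estimate that is uniform in $\theta$. Put
\[
 \omega(\sigma)=(1-\theta)\sigma+\sigma^2 .
\]

\begin{proposition}\label{prop:regularity}
Let $\theta\in[0,1]$ and $R\ge1$. Let $U,W\in C^\infty([0,\infty)^2)$ and the functions $f_i,b_i$ be supported in $[0,R]^2$, and suppose that
\[
 LU=W+f_1+\partial_\sigma b_1,\qquad LW=f_2+\partial_\sigma b_2\qquad\text{in }(0,\infty)^2 .
\]
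Assume that $U=0$, $W=\theta G$ and $\partial_\sigma U=(1-\theta)G$ at $\sigma=0$, and that
\[
 E:=\big\lVert(|f_1|+|b_1|)/\omega+|f_2|+|b_2|\big\rVert_{L^6}<\infty .
\]
Then there is a constant $C$, depending only on $R$, such that the $C^{1/4}$-norms of $U$, $W$ and $G$ are at most $CE$, and
\begin{equation}\label{eq:expansion}
 \big|U(t,\sigma)-\big((1-\theta)\sigma+\tfrac\theta2\sigma^2\big)G(t)\big|\le CE\,\sigma^{1/2}\omega(\sigma)\qquad(0\le\sigma\le R).
\end{equation}
\end{proposition}

\begin{proof}
Replace $b_1$ by $b_1+\int_0^\sigma f_1$ and $b_2$ by $b_2-\int_\sigma^\infty f_2$. As $\omega$ is increasing, the functions $b:=b_1/\omega$ and $b_2$ then have $L^6$-norm at most $CE$, and we may take $f_1=f_2=0$. In the variable $s=R-t\le R$, all functions vanish for $s<0$, and
\[
 (\partial_s-\partial_\sigma^2)U=-W-\partial_\sigma b_1,\qquad(\partial_s-\partial_\sigma^2)W=-\partial_\sigma b_2 .
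\]

In this proof, H\"older continuity and homogeneity refer to the parabolic distance $|(s,y)|=|s|^{1/2}+|y|$. If a kernel $\kappa$ is smooth away from the origin and homogeneous of degree $-2$, then $\norm{\kappa(\cdot+h)-\kappa}_{L^{6/5}}\le C|h|^{1/2}$ by scaling. Hence
\begin{equation}\label{eq:morrey}
 \norm{\kappa*F}_{C^{1/2}(\{s\le R\})}\le C\norm F_{L^6}
\end{equation}
whenever $\kappa$ and $F$ vanish for $s<0$.

\emph{Step 1: the boundary function.} We take Laplace transforms in $s$, with dual variable $p^2$. The resulting convolution formulae are causal, so the way in which the solution is continued beyond $s=R$ plays no role. Test the first equation with $2pe^{-p\sigma}$ and the second with $\sigma e^{-p\sigma}$, and eliminate $\int e^{-p\sigma}\widehat W\,d\sigma$. This gives
\[
 \big(\theta+2(1-\theta)p\big)\widehat G=-\int_0^\infty\big(2p^2e^{-p\sigma}\widehat b_1+\partial_\sigma(\sigma e^{-p\sigma})\widehat b_2\big)\,d\sigma .
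\]
Let $m=(\theta+2(1-\theta)p)^{-1}$. Since $2(1-\theta)pm=1-\theta m$, we get
\[
 -\widehat G=m\int_0^\infty\big(2p^2\sigma^2e^{-p\sigma}\,\widehat b+\partial_\sigma(\sigma e^{-p\sigma})\widehat b_2\big)\,d\sigma+(1-\theta m)\int_0^\infty p\sigma e^{-p\sigma}\,\widehat b\,d\sigma .
\]
The transform of $k$ is $e^{-p\sigma}/2p$. So the three kernels here are the transforms of multiples of $\sigma^2k'''$, $(\sigma k')'$ and $\sigma k''$, all of which have degree $-2$. Moreover, $m=\int_0^\infty e^{-r\theta}e^{-2r(1-\theta)p}\,dr$ is the transform of a positive measure. Its mass on $[0,R]$ is at most $e^Rm|_{p=1}\le e^R$. Thus \eqref{eq:morrey} gives $\norm G_{C^{1/2}}\le CE$.

\emph{Step 2: H\"older bounds.} The function $W$ is the sum of the Poisson integral of $\theta G$ and of $-k'*b_2$, where $b_2$ is extended evenly in $\sigma$. Therefore $\norm W_{C^{1/2}}\le CE$. The same argument applies to $U$, once its compactly supported right side is written as a $\sigma$-derivative.

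\emph{Step 3: the expansion.} Write $U=U_0+(1-\theta)U_1+U_2$. Here $U_0$ is the Dirichlet potential of $-W$, and $U_j$ is that of $-\partial_\sigma(\sigma^jb)$ for $j=1,2$. The boundary Schauder estimate for the heat equation \cite[Chapter~IV]{LSU} bounds $U_0$ in $C^{2+1/2}$. As $\partial_\sigma^2U_0=W=\theta G$ at $\sigma=0$, it follows that
\[
 U_0=N_0(s)\sigma+\tfrac\theta2G\sigma^2+O(E\sigma^{5/2}).
\]
For $j=1,2$, the function $U_j$ is obtained from $b$ by means of the kernel $y^j[k'(s,y-\sigma)-k'(s,y+\sigma)]$. By scaling,
\[
 \big\lVert y^j\big[k'(s,y-\sigma)-k'(s,y+\sigma)+2\sigma k''(s,y)\big]\big\rVert_{L^{6/5}(ds\,dy)}=C_j\sigma^{j+1/2}.
\]
The constant $C_j$ is finite, because the singularities have degree at least $-2$ and the decay at infinity has degree $j-5\le-3$. Hence $U_j=N_j(s)\sigma+O(E\sigma^{j+1/2})$. The linear terms add up to $\sigma\,\partial_\sigma U|_{\sigma=0}=(1-\theta)G\sigma$, which proves \eqref{eq:expansion}.
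\end{proof}

\section{A strong maximum principle in high dimensions}\label{sec:smp}

The following theorem is the core of the article.

\begin{theorem}\label{thm:smp}
For every $K\ge1$ there exists $n_1(K)$ such that, for $n\ge n_1(K)$, Assumptions~\ref{ass} imply
\[
 w+\partial_du>0\ \text{ on }\partial\Omega,\qquad u>0\ \text{ in }\Omega,\qquad w<u\ \text{ on }\{d\ge2\}.
\]
\end{theorem}

It suffices to prove the following at every boundary point, once that point is moved to the origin with inward normal $e_n$:
\begin{equation}\label{eq:goal}
 (w+\partial_du)(0)>0,\qquad u(\sigma e_n)>0\ \ (0<\sigma\le2),\qquad w(2e_n)<u(2e_n).
\end{equation}
Indeed, $-\Delta(u-w)=\mu(u-w)+w\ge0$ in $\{d>2\}$, so positivity of $u-w$ on $\{d=2\}$ propagates to the inside.

We argue by contradiction. For the rest of this section, fix a sequence of data that satisfy Assumptions~\ref{ass} with the same $K$ and with $n\to\infty$, and for which \eqref{eq:goal} fails. We suppress the index, pass to subsequences freely, and take $n$ large. Constants may depend on $K$ and on fixed test functions, but never on $n$. We normalize
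\begin{equation}\label{eq:normal}
 \int_0^4(u+w)(\sigma e_n)\,d\sigma=1 .
\end{equation}
This is possible: if the integral vanished, then the classical strong maximum principle would give first $w=0$ and then $u=0$.

\subsection*{Coordinates}
We work in the ball $B_{\rho/2}$ and write $x=(x',x_n)$. Let $\cG(x')=c_n|x'|^{3-n}$ be the fundamental solution of $-\Delta$ in $\R^{n-1}$. Put
\[
 \dm=\cG(x')\,dx,\qquad T(x)=\frac{|x'|^2}{2n}.
\]
On the axis we have $d(\sigma e_n)=\sigma$ and $\nabla d=e_n$. Taylor expansion from the axis gives
\begin{equation}\label{eq:taylor}
 |d-x_n|\le KT,\qquad|\nabla d-e_n|\le|x'|/\rho,\qquad|x'\cdot\nabla d|\le2KT .
\end{equation}
Also $|\Delta d|\le K$. Where $T$ and $d$ are bounded, we thus have $|x|\le C\sqrt n$, which is much smaller than $\rho$. If $\psi(t,\sigma)$ vanishes for large $t$ and for large $\sigma$, we may therefore regard $\psi=\psi(T,d)$ as a function on $\overline\Omega\cap B_{\rho/2}$ and extend it by zero.

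Away from the axis, $\Delta(\cG\psi)=\cG\cL_n\psi$, where
\begin{equation}\label{eq:Ln}
 \cL_n\psi=\psi_{\sigma\sigma}+\beta\psi_\sigma-\Big(1-\frac5n\Big)\psi_t+\frac{2T}n\psi_{tt}+\frac{2\,x'\cdot\nabla d}{n}\psi_{t\sigma}
\end{equation}
and $\beta=\Delta d-2(n-3)\,x'\cdot\nabla d/|x'|^2$. Note that $|\beta|\le3K$. For $\psi\in C^{1,1}$, Green's formula gives
\begin{align}
 \int_\Omega u(\cL_n\psi+\mu\psi)\dm&=\int_\Omega w\psi\dm+\int_0^\infty u(\sigma e_n)\psi(0,\sigma)\,d\sigma+\int_{\partial\Omega}\cG\psi\,\partial_du\,dS,\label{eq:greenu}\\
 \int_\Omega w(\cL_n\psi-a\psi)\dm&=\int_0^\infty w(\sigma e_n)\psi(0,\sigma)\,d\sigma .\label{eq:greenw}
\end{align}
In \eqref{eq:greenw} we require that $\psi=\psi_\sigma=0$ at $\sigma=0$. If $\psi\ge0$, then all terms on the right are non-negative.

\subsection*{The limit measures}
We first show that the normalization on the axis controls the mass nearby.

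\begin{lemma}\label{lem:mass}
For each $R\ge1$ there exists $C_R$ such that, for every $j\in\mathbb N$,
\[
 \limsup_{n\to\infty}\int_{\{T<R,\ 0<d<j\}}(u+w)\dm\le C_Re^{5Kj}.
\]
\end{lemma}

\begin{proof}
The function $v=2u-w$ solves $\Delta v=-\mu v$, and $0\le u\le v\le2u$ in $\{d>2\}$. Let $r=\rho/2$. Then $v(x)e^{\sqrt\mu\,x_{n+1}}$ is non-negative and harmonic in the ball of $\R^{n+1}$ with radius $r$ and center $(2+r)e_n$.

Consider a ball of radius $r$ centered at $0$, a boundary point $\xi$, and a unit vector $e$. For $0<s<r$, its Poisson kernel satisfies
\[
 -\partial_s\log\frac{r^2-s^2}{|se-\xi|^{n+1}}=\frac{2s}{r^2-s^2}+(n+1)\frac{s-\xi\cdot e}{|se-\xi|^2}\le\frac1{r-s}+\frac{n+1}{r+s}.
\]
As $(n+1)/r\le4K$, the function $v(\sigma e_n)e^{-4K\sigma}/(\sigma-2)$ is non-increasing on $(2,2+r)$. Comparing with $\sigma\in(3,4)$ and using \eqref{eq:normal}, we obtain
\begin{equation}\label{eq:axis}
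 \int_0^j(u+w)(\sigma e_n)\,d\sigma\le Ce^{5Kj}\qquad(j\le r).
\end{equation}

Next, let $M=160K^2$ and $\phi(t)=e^{-Mt}(1-t/2R)_+^2$. We have $\phi'\le-M\phi$, and $\phi'^2\le2\phi\phi''$ because $\sqrt\phi$ is convex. For an integer $i\ge0$, let $\zeta(\sigma)=\sin(\pi(\sigma-i)/3)$ on $[i,i+3]$ and $\zeta=0$ elsewhere. Take $\psi=\phi y$, where $y=\zeta^l$ and $l\in\{2,4\}$.

By \eqref{eq:taylor}, the last term of \eqref{eq:Ln} has modulus at most
\[
 \frac{4KT}n|\phi'y'|\le\frac{2T}n\phi''y+\frac{4K^2T}n\,\phi\,\frac{y'^2}y .
\]
Hence, for $i<\sigma<i+3$ and $n\ge256K^2R$,
\begin{align*}
 \cL_n\psi&\ge\phi\Big(y''-3K|y'|-\frac{8K^2R}n\frac{y'^2}y+\frac M2y\Big)\\
 &\ge\phi\,\zeta^{l-2}(\zeta'^2+3\zeta^2)\ \ge\ \phi\,\zeta^{l-2}+2\psi .
\end{align*}
Using $l=4$ in \eqref{eq:greenw}, together with \eqref{eq:axis}, gives $\int w\phi\zeta^2\dm\le Ce^{5Ki}$. Using $l=2$ in \eqref{eq:greenu} then gives
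\[
 \int_{\{i<d<i+3\}}u\phi\dm\le Ce^{5Ki}.
\]
Summing over $i$ proves the claim for $u$, and therefore for $w$ on $\{d>2\}$. Finally, apply \eqref{eq:greenu} to a smooth cut-off function $\psi\ge0$ that equals $1$ on $[0,R]\times[0,2]$. This yields $\int w\psi\dm\le\int u|\cL_n\psi+\mu\psi|\dm\le C_R$.
\end{proof}

The drift $\beta$ depends on the direction of $x'$, and it is of order one. The next lemma shows that, in the limit, $u$ and $w$ charge only the directions in which it takes its mean value.

Let $A$ be the upper left $(n-1)\times(n-1)$ block of $D^2d(0)$. Put
\[
 h=\operatorname{tr}A=\Delta d(0),\qquad \eta(x')=(n-1)\frac{x'\cdot Ax'}{|x'|^2}-h .
\]
Then $|h|\le K$ and $|\eta|\le2K$. We may assume that $a,\mu,\theta$ and $h$ converge, and we denote their limits by the same letters. By Lemma~\ref{lem:mass}, we may also assume that the images of $u\dm$ and $w\dm$ under the map $x\mapsto(T,d,\eta)$ converge vaguely. Call the limits $\mathsf U$ and $\mathsf W$; they are measures on $[0,\infty)^2\times[-2K,2K]$.

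\begin{lemma}\label{lem:concentration}
On $\{t>0\}$, the measures $\mathsf U$ and $\mathsf W$ are carried by $\{\eta=0\}$. Their marginals $U,W$ in the variables $(t,\sigma)$ satisfy
\begin{equation}\label{eq:limit}
 LU+h\,\partial_\sigma U+\mu U=W,\qquad LW+h\,\partial_\sigma W=aW
\end{equation}
in the sense of distributions on $(0,\infty)^2$.
\end{lemma}

\begin{proof}
The following estimates hold uniformly where $d$ is bounded and $T$ lies in a compact subset of $(0,\infty)$. Since $|x|\le C\sqrt n$ and $\norm{D^3d}\le K^2/n^2$, we have
\[
 \Delta d=h+O(n^{-1/2}),\qquad (n-3)\frac{x'\cdot\nabla d}{|x'|^2}=h+\eta+O(n^{-1/2}).
\]
Therefore $\beta=-h-2\eta+O(n^{-1/2})$. The function $\eta$ is homogeneous of degree zero, and on the unit sphere of $\R^{n-1}$ it is a spherical harmonic of degree two. Thus
\[
 x'\cdot\nabla\eta=0,\qquad\Delta\eta=-\frac{n-1}{n}\,\frac\eta T,\qquad|\nabla\eta|\le\frac{4K}{|x'|}=O(n^{-1/2}).
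\]
So, for $\psi\in C_c^\infty((0,\infty)\times\R^2)$ evaluated at $(T,d,\eta)$, we get $\cG^{-1}\Delta(\cG\psi)=\cL_\infty\psi+O(n^{-1/2})$, where
\[
 \cL_\infty=\partial_\sigma^2-(h+2\eta)\partial_\sigma-\partial_t-\frac\eta t\,\partial_\eta .
\]
Green's formula, as in \eqref{eq:greenu}, now gives in the limit
\begin{equation}\label{eq:sub}
 \int(\cL_\infty\psi+\mu\psi)\,d\mathsf U\ge\int\psi\,d\mathsf W\qquad(\psi\ge0).
\end{equation}
If $\psi$ is supported in $\{\sigma>0\}$, then equality holds in \eqref{eq:sub}, and also $\int(\cL_\infty\psi-a\psi)\,d\mathsf W=0$.

Let $F\ge0$ be smooth and bounded, and let it vanish near $0$. Let $\chi\ge0$ be smooth and non-decreasing, and let it vanish near $0$ as well. Take
\[
 \psi=e^{70K^2t-6K\sigma}\chi(t)F(\eta/t).
\]
As $|\eta|\le2K$, this function vanishes for large $t$ on the support of the measures. By Lemma~\ref{lem:mass}, a cut-off at large $\sigma$ can be removed, so $\psi$ is allowed in \eqref{eq:sub}. The operator $\partial_t+(\eta/t)\partial_\eta$ annihilates $F(\eta/t)$. Hence
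\[
 \cL_\infty\psi+\mu\psi\le(36K^2+30K^2+2-70K^2)\psi\le-\psi ,
\]
and \eqref{eq:sub} forces $\int\psi\,d(\mathsf U+\mathsf W)=0$. Varying $F$ and $\chi$ proves the first assertion. Test functions that do not depend on $\eta$ now give \eqref{eq:limit}.
\end{proof}

\subsection*{Pointwise convergence}
Vague convergence says nothing about the values on the axis. To reach them, we use Gaussian averages.

Fix $R\ge4$ and a smooth function $0\le\chi\le1$ that equals $1$ on $[-R,R]$ and is supported in $(-2R,2R)$. Let $\Gamma_t(x')$ be the heat kernel of $\R^{n-1}$. For $f\in C^\infty(\overline\Omega)$, put
\[
 \xi=\chi(t)\chi(T)\chi(d),\qquad\Xi=\Gamma_t\,\xi^{48},\qquad\bar f(t,\sigma)=\int_{\{d=\sigma\}}f\,\Xi\,dS .
\]
By \eqref{eq:taylor}, the relevant level sets of $d$ are graphs over $x'$, with $dS=dx'/\partial_nd$. So $\bar f$ is smooth on $[0,\infty)^2$, and $\bar f(0,\sigma)=f(\sigma e_n)$ for $\sigma\le R$. At $\sigma=0$, the boundary conditions become
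\[
 \bar u=0,\qquad\bar w=\theta\bar G,\qquad\partial_\sigma\bar u=(1-\theta)\bar G,\qquad\text{where }\bar G:=(\bar w+\partial_\sigma\bar u)|_{\sigma=0}.
\]
In particular, $\bar G\ge0$ and $\bar G(0)=(w+\partial_du)(0)$.

\begin{lemma}\label{lem:pointwise}
The functions $\bar u,\bar w,\bar G$ are bounded in $C^{1/4}$, and
\begin{equation}\label{eq:uniform}
 \big|\bar u-\big((1-\theta)\sigma+\tfrac\theta2\sigma^2\big)\bar G\big|\le C\sigma^{1/2}\omega(\sigma)\qquad(\sigma\le R),
\end{equation}
uniformly in $n$. On $(0,R)^2$, the functions $\bar u$ and $\bar w$ converge uniformly to densities of $U$ and $W$.
\end{lemma}

\begin{proof}
We integrate $\Delta f$ against $\psi(d)\Xi$, where $\psi\in C_c^\infty(0,\infty)$, and use $|\nabla d|=1$. This gives
\[
 L\bar f=\overline{\Delta f}+\partial_\sigma\int_{\{d=\sigma\}}f\,(\Xi\Delta d+2\nabla d\cdot\nabla\Xi)\,dS+\int_{\{d=\sigma\}}f\,(\partial_t\Xi-\Delta\Xi)\,dS .
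\]
We have $\nabla\Gamma_t=-x'\Gamma_t/2t$ and $x'\cdot\nabla T=2T$. The functions $\partial_t\xi$, $\nabla\xi$ and $\Delta\xi$ are bounded. By \eqref{eq:taylor}, both brackets therefore have modulus at most $C\Gamma_t\,\xi^{46}(1+T/t)$.

For $f\ge0$ and $0<t,\sigma<2R$, let
\[
 f^*(t,\sigma)=\int_{\{d=\sigma,\ T<2R\}}f\,\Gamma_t\,(1+T/t)^{24}\,dS .
\]
By H\"older's inequality, $(\bar u,\bar w)$ solves the system in Proposition~\ref{prop:regularity}, with $2R$ in place of $R$ and with
\[
 |f_1|+|b_1|\le C\,\bar u^{23/24}(u^*)^{1/24},\qquad|f_2|+|b_2|\le C\,\bar w^{23/24}(w^*)^{1/24}.
\]
The terms $-\mu\bar u$ and $a\bar w$ are included in $f_1$ and $f_2$.

Let $Y$ be $2/n$ times a Gamma random variable with shape parameter $(n-3)/2$. The substitution $y=|x'|^2/4t$ shows that
\begin{equation}\label{eq:gamma}
 \int_0^\infty g(t)\Gamma_t(x')\,dt=\cG(x')\,\mathbb E\,g(T/Y)
\end{equation}
for non-negative or bounded $g$. Each moment of $Y$ is bounded in $n$, and $Y\to1$ in probability. Hence the coarea formula and Lemma~\ref{lem:mass} give $\iint(u^*+w^*)\,dt\,d\sigma\le C$. Since $\omega\ge\sigma^2$, it follows that
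\[
 \iint(u^*/\omega)^{1/4}\le\Big(\iint u^*\Big)^{1/4}\Big(\iint\sigma^{-2/3}\Big)^{3/4}\le C .
\]

Put $S=\norm{\bar u/\omega}_\infty+\norm{\bar w}_\infty$. For each $n$ this is finite, by smoothness and the boundary conditions. The preceding estimates show that the quantity $E$ in Proposition~\ref{prop:regularity} satisfies $E\le CS^{23/24}$. That proposition gives $S\le CE$. Thus $S\le C$ and $E\le C$, and the uniform estimates follow.

Finally, let $\psi\in C_c((0,R)^2)$. By \eqref{eq:gamma},
\[
 \iint\psi\,\bar u\,dt\,d\sigma=\int_\Omega u\,\chi(T)^{48}\,\mathbb E\,\psi(T/Y,d)\dm .
\]
The right side converges to $\int\psi\,dU$, by Lemma~\ref{lem:mass} and the uniform continuity of $\psi$. The same holds for $w$. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smp}]
We apply Lemma~\ref{lem:pointwise} for $R=4,5,\dots$ and pass to a diagonal subsequence. Then $U$ and $W$ are continuous non-negative functions on $[0,\infty)^2$, and $\bar G$ converges to a continuous function $G\ge0$. We have $W\le U$ for $\sigma\ge2$ and $W(t,0)=\theta G(t)$. By \eqref{eq:uniform}, $U/\sigma\to(1-\theta)G$ as $\sigma\downarrow0$. By \eqref{eq:normal}, $\int_0^4(U+W)(0,\sigma)\,d\sigma=1$.

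Multiply $U$ and $W$ by $e^{h\sigma/2+(\mu-h^2/4)t}$, and multiply $G$ by $e^{(\mu-h^2/4)t}$. Since $a+\mu=2$, this turns \eqref{eq:limit} into the system of Proposition~\ref{prop:liouville} and preserves the other properties. Therefore
\[
 G(0)>0,\qquad U(0,\sigma)>0\ \ (\sigma>0),\qquad W(0,2)<U(0,2).
\]
By uniform convergence, the first and third inequalities in \eqref{eq:goal} hold for large $n$.

For $\sigma\le1$ we have $(1-\theta)\sigma+\frac\theta2\sigma^2\ge\frac12\omega(\sigma)$. So \eqref{eq:uniform} gives, for large $n$,
\[
 u(\sigma e_n)\ge\omega(\sigma)\big(\tfrac14G(0)-C\sigma^{1/2}\big).
\]
This is positive on an interval $(0,\sigma_0]$ that does not depend on $n$. On $[\sigma_0,2]$, positivity follows from uniform convergence. Thus \eqref{eq:goal} holds for large $n$, a contradiction.
\end{proof}

\section{Sufficient conditions for eventual positivity}\label{sec:sufficient}

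We treat vibration and buckling together. Fix $a\ge0$. For $\gamma\in[0,\infty)$, let
\begin{equation}\label{eq:quotient}
 \mu_\gamma=\min_{0\ne u\in H^2\cap H_0^1(\Omega)}\frac{\int_\Omega(|\Delta u|^2+a|\nabla u|^2)+\gamma\int_{\partial\Omega}|\partial_du|^2}{\int_\Omega(|\nabla u|^2+au^2)} .
\end{equation}
Let $\mu_\infty$ be the minimum of the same quotient over $H_0^2(\Omega)$, where the boundary term is absent. Denote by $E_\gamma$ the finite-dimensional space formed by the minimizers and $0$.

\begin{theorem}\label{thm:general}
Let $K\ge1$ and $n\ge n_1(2K)$. Let $\Omega\subseteq\R^n$ be $\rho$-regular with
\begin{equation}\label{eq:hyp}
 \rho\sqrt{\lambda_D}\ge n/K .
\end{equation}
Then, for every $a\ge0$, the space $E_\infty$ is spanned by a function $\varphi$ with $\varphi\ge cd^2$ for some $c>0$.
\end{theorem}

\begin{proof}
We first collect some standard facts. Each $u\in E_\gamma$ is smooth on $\overline\Omega$, and $w:=\Delta u+\mu_\gamma u$ solves $\Delta w=aw$. For $\gamma<\infty$, the natural boundary condition is $w=\gamma\,\partial_du$. Expansion in Dirichlet eigenfunctions shows that $\mu_0=\lambda_D$ and that $E_0$ is spanned by the Dirichlet ground state. The map $\gamma\mapsto\mu_\gamma$ is non-decreasing and continuous on $[0,\infty]$. If $\gamma_j\to\gamma$, then normalized elements of $E_{\gamma_j}$ have a subsequence that converges weakly in $H^2$ to a non-zero element of $E_\gamma$. If $\gamma<\infty$, this convergence holds in $C^2(\overline\Omega)$; to see this, bootstrap the two Dirichlet problems for $u$ and $w$.

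Put $\ell=\ell_\gamma=\sqrt{(a+\mu_\gamma)/2}$. Call a non-zero $u\in E_\gamma$ \emph{admissible} if
\[
 u\ge0\ \text{ and }\ w\ge0\ \text{ in }\Omega,\qquad w\le\ell^2u\ \text{ in }\{d>2/\ell\}.
\]
By \eqref{eq:hyp}, the dilated domain $\ell\Omega$ is $n/(2K)$-regular. For admissible $u$, the functions $u(\cdot/\ell)$ and $\ell^{-2}w(\cdot/\ell)$ satisfy Assumptions~\ref{ass} on $\ell\Omega$. The parameters are $2K$, $a/\ell^2$, $\mu_\gamma/\ell^2$, and $\theta=\gamma/(\gamma+\ell)$, with $\theta=1$ for $\gamma=\infty$. Theorem~\ref{thm:smp} therefore shows that every admissible $u$ satisfies
\begin{equation}\label{eq:strict}
 \begin{gathered}
 u>0\ \text{ in }\Omega,\qquad w<\ell^2u\ \text{ on }\{d\ge2/\ell\},\\
 \partial_du>0\ \text{ on }\partial\Omega\ \text{ if }\gamma<\infty,\qquad \Delta u>0\ \text{ on }\partial\Omega\ \text{ if }\gamma=\infty .
 \end{gathered}
\end{equation}
Conversely, \eqref{eq:strict} implies admissibility. Indeed, it gives $w\ge0$ on $\partial\Omega$, and hence in $\Omega$ by the maximum principle.

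The conditions \eqref{eq:strict} persist under $C^2$-small changes of $u$ within $E_\gamma$. For $\gamma=\infty$, this follows from Taylor's formula along normals, since $\partial_d^2u=\Delta u$ on $\partial\Omega$. For $\gamma<\infty$, they also persist under small simultaneous changes of $u$ and $\gamma$.

Let $I$ be the set of all $\gamma\in[0,\infty]$ for which $E_\gamma$ contains an admissible function. For $\gamma\in I$, the admissible functions form a non-empty, open and closed subset of $E_\gamma\setminus\{0\}$. This subset is proper, because $u$ and $-u$ cannot both be admissible. Hence $E_\gamma\setminus\{0\}$ is disconnected, which means that $\dim E_\gamma=1$.

We have $0\in I$, as $w=0$ for $\gamma=0$. The set $I$ is closed, because the defining inequalities pass to weak limits in $H^2$. Finally, let $\gamma\in I$ be finite. Since $\dim E_\gamma=1$, normalized minimizers for nearby parameters are, up to sign, $C^2$-close to the admissible one. So they satisfy \eqref{eq:strict}, and $I$ contains a neighborhood of $\gamma$. It follows that $I=[0,\infty]$. For $\gamma=\infty$, the conditions \eqref{eq:strict} give $u\ge cd^2$.
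\end{proof}

For $a=0$, the number $\mu_\infty$ is the lowest buckling eigenvalue, which we denote by $\lambda_B$. The other values of $a$ cover all tensions, and all compressions below the buckling load, with the same bound on the dimension.

\begin{corollary}\label{cor:semigroup}
Let $\Omega$ be as in Theorem~\ref{thm:general} and let $\tau>-\lambda_B$. Consider $A_\tau=-\Delta^2+\tau\Delta$ with domain $H^4\cap H_0^2(\Omega)$. Then the lowest eigenvalue $\lambda$ of $-A_\tau$ is simple and has an $L^2$-normalized eigenfunction $\varphi\ge cd^2$. Moreover, there is $t_0$ such that
\[
 \tfrac12\langle f,\varphi\rangle\varphi\le e^{\lambda t}e^{tA_\tau}f\le2\langle f,\varphi\rangle\varphi\qquad(t\ge t_0,\ 0\le f\in L^2(\Omega)).
\]
\end{corollary}

\begin{proof}
As $\tau>-\lambda_B$, we have $\lambda>0$. Choose $a,\mu>0$ with $a-\mu=\tau$ and $a\mu=\lambda$. On $H_0^2(\Omega)$, the numerator in \eqref{eq:quotient} minus $\mu$ times the denominator equals
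\[
 \int_\Omega\big(|\Delta u|^2+\tau|\nabla u|^2-\lambda u^2\big).
\]
This is non-negative and vanishes exactly on $\ker(\lambda+A_\tau)$. Thus $\mu_\infty=\mu$ and $E_\infty=\ker(\lambda+A_\tau)$, and Theorem~\ref{thm:general} gives the first assertion.

The rest is the argument of \cite{DG}. By elliptic regularity, $e^{A_\tau}$ maps $L^2$ boundedly into $C^2(\overline\Omega)\cap H_0^2(\Omega)$. So $|e^{A_\tau}f|\le C\norm f_2\,d^2$ and, by duality, $\norm{e^{A_\tau}f}_2\le C\int|f|d^2$. Write $e^{tA_\tau}=e^{A_\tau}e^{(t-2)A_\tau}e^{A_\tau}$ and let $\varepsilon>0$ be the spectral gap. Then
\[
 \big|e^{\lambda t}e^{tA_\tau}f-\langle f,\varphi\rangle\varphi\big|\le Ce^{-\varepsilon t}\,d^2\int_\Omega|f|\,d^2\qquad(t\ge2).
\]
Since $\varphi\ge cd^2$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first positive zero of the Bessel function $J_{n/2-1}$ exceeds $n/2-1$. For $n\ge4$, the Faber--Krahn inequality thus gives $\sqrt{\lambda_D}\ge n/(4K\rho)$. So \eqref{eq:hyp} holds with $4K$ in place of $K$. Assertions (i) and (ii) are Corollary~\ref{cor:semigroup} with $\tau=0$, and (iii) is Theorem~\ref{thm:general} with $a=0$.
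\end{proof}

\section{Applications}\label{sec:applications}

\subsection*{Domains given by a defining function}
The hypotheses of Theorem~\ref{thm:main} can be read off from a defining function.

\begin{corollary}\label{cor:defining}
For each $M\ge1$, the conclusions of Theorem~\ref{thm:main} hold for all sufficiently large $n$ and all domains $\Omega=\{F<0\}\subseteq B_M\subseteq\R^n$, where $F$ is smooth, $|\nabla F|\ge1/M$ on $\partial\Omega$, and $\norm{D^jF}\le M$ for $j=1,2,3$ within distance $1$ of $\Omega$.
\end{corollary}

\begin{proof}
It suffices to show that $\Omega$ is $\rho$-regular with $\rho$ depending only on $M$. Let $N=-\nabla F/|\nabla F|$. Taylor's formula gives $|N(x)\cdot(y-x)|\le M^2|y-x|^2$ for $x,y\in\partial\Omega$. By \cite[Theorem~4.18]{Federer}, the nearest point on $\partial\Omega$ is unique where $|d|<1/(2M^2)$, and so $d$ is smooth there. Differentiating the identity $\nabla d(x)=N(x-d\nabla d)$ gives
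\[
 (I+d\,DN)\,D^2d=DN\,(I-\nabla d\otimes\nabla d),
\]
where $DN$ is evaluated at the nearest boundary point. For $|d|\le c(M)$, this identity and its derivative bound $\norm{D^2d}$ and $\norm{D^3d}$ in terms of $M$ alone.
\end{proof}

In particular, fix $R>1$. For large $n$, the semigroup is uniformly eventually positive on all ellipsoids with axis ratio at most $R$, and on the shell $\{1<|x|<R\}$.

More generally, let $D=\{f<0\}\subseteq\R^N$ be any bounded domain, where $f$ is smooth and $0$ is a regular value of $f$. Consider
\[
 \Omega_n=\{(x,y)\in\R^N\times\R^{n-N}:f(x)+|y|^2<0\}.
\]
On $\partial\Omega_n$, the gradient of the defining function has squared length $|\nabla f|^2-4f$, which is bounded below on $\overline D$. So Corollary~\ref{cor:defining} applies with $M$ independent of $n$. Hence \emph{every smooth bounded domain is a cross-section, and a deformation retract, of a domain on which the clamped biharmonic heat semigroup is uniformly eventually positive}. This includes the smooth counterexamples to Szeg\H{o}'s hypothesis.

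\subsection*{A maximum principle}
Schnieders and Sweers \cite{SS} proved the following for smooth bounded domains. If a simple eigenvalue of \eqref{eq:plate} has an eigenfunction $\varphi\ge cd^2$, then the clamped resolvent $(\Delta^2-\lambda)^{-1}$ is positive for all $\lambda$ in a left neighborhood of that eigenvalue. Theorem~\ref{thm:main} verifies their hypothesis, so this uniform maximum principle holds on all of the domains above.

\subsection*{The dependence on $K$}
Finally, we show that $n_0$ cannot be chosen independently of $K$.

\begin{proposition}\label{prop:sharp}
For every $n\ge2$ there is a smooth bounded domain in $\R^n$ on which no first eigenfunction of \eqref{eq:plate} is non-negative.
\end{proposition}

\begin{proof}
By \cite{CDS}, there is a planar annulus $D$ on which all first eigenfunctions change sign. Let $\lambda$ be its lowest eigenvalue. By compactness, there is $\varepsilon>0$ such that $\int|\Delta f|^2\ge(\lambda+\varepsilon)\int f^2$ for all $0\le f\in H_0^2(D)$.

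Let $n\ge3$ and $\Omega\subseteq D\times\R^{n-2}$. For $0\le u\in H_0^2(\Omega)$, Plancherel's theorem gives
\[
 \int|\Delta u|^2\ge\int|(\partial_1^2+\partial_2^2)u|^2\ge(\lambda+\varepsilon)\int u^2 .
\]
On the other hand, some function $g(x)\chi(y/R)\in C_c^\infty(D\times\R^{n-2})$, with $R$ large, has Rayleigh quotient less than $\lambda+\varepsilon$. Any smooth bounded domain $\Omega\subseteq D\times\R^{n-2}$ that contains its support has the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arora} S.~Arora, \emph{Locally eventually positive operator semigroups}, J. Operator Theory \textbf{88} (2022); arXiv:2101.11386.

\bibitem{Boggio} T.~Boggio, \emph{Sulle funzioni di Green d'ordine $m$}, Rend. Circ. Mat. Palermo \textbf{20} (1905), 97--135.

\bibitem{Coffman} C.~V. Coffman, \emph{On the structure of solutions to $\Delta^2u=\lambda u$ which satisfy the clamped plate conditions on a right angle}, SIAM J. Math. Anal. \textbf{13} (1982), 746--757.

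\bibitem{CDS} C.~V. Coffman, R.~J. Duffin, and D.~H. Shaffer, \emph{The fundamental mode of vibration of a clamped annular plate is not of one sign}, in: Constructive Approaches to Mathematical Models, Academic Press, 1979, 267--277.

\bibitem{DS} A.~Dall'Acqua and G.~Sweers, \emph{The clamped-plate equation for the lima\c{c}on}, Ann. Mat. Pura Appl. \textbf{184} (2005), 361--374.

\bibitem{DG} D.~Daners and J.~Gl\"uck, \emph{A criterion for the uniform eventual positivity of operator semigroups}, Integral Equations Operator Theory \textbf{90} (2018), art.~46.

\bibitem{DGKa} D.~Daners, J.~Gl\"uck, and J.~B. Kennedy, \emph{Eventually positive semigroups of linear operators}, J. Math. Anal. Appl. \textbf{433} (2016), 1561--1593.

\bibitem{DGKb} D.~Daners, J.~Gl\"uck, and J.~B. Kennedy, \emph{Eventually and asymptotically positive semigroups on Banach lattices}, J. Differential Equations \textbf{261} (2016), 2607--2649.

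\bibitem{DGM} D.~Daners, J.~Gl\"uck, and J.~Mui, \emph{Local uniform convergence and eventual positivity of solutions to biharmonic heat equations}, arXiv:2111.02753.

\bibitem{Davey} B.~Davey, \emph{Parabolic theory as a high-dimensional limit of elliptic theory}, Arch. Ration. Mech. Anal. \textbf{228} (2018), 159--196.

\bibitem{DiosPont} J.~de Dios Pont, \emph{Convex sets can have interior hot spots}, arXiv:2412.06344.

\bibitem{ES} S.~Eichmann and R.~M. Sch\"atzle, \emph{Positivity for the clamped plate equation under high tension}, arXiv:2106.09341.

\bibitem{Federer} H.~Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. \textbf{93} (1959), 418--491.

\bibitem{GG} F.~Gazzola and H.-Ch. Grunau, \emph{Eventual local positivity for a biharmonic heat equation in $\R^n$}, Discrete Contin. Dyn. Syst. Ser. S \textbf{1} (2008), 83--87.

\bibitem{GaSw} F.~Gazzola and G.~Sweers, \emph{On positivity for the biharmonic operator under Steklov boundary conditions}, Arch. Ration. Mech. Anal. \textbf{188} (2008), 399--427.

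\bibitem{Glueck} J.~Gl\"uck, \emph{Evolution equations with eventually positive solutions}, arXiv:2202.10133.

\bibitem{GR} H.-Ch. Grunau and F.~Robert, \emph{Positivity and almost positivity of biharmonic Green's functions under Dirichlet boundary conditions}, Arch. Ration. Mech. Anal. \textbf{195} (2010), 865--898.

\bibitem{GrSw} H.-Ch. Grunau and G.~Sweers, \emph{The maximum principle and positive principal eigenfunctions for polyharmonic equations}, in: Reaction Diffusion Systems, Dekker, 1998, 163--182.

\bibitem{KKM} V.~A. Kozlov, V.~A. Kondrat'ev, and V.~G. Maz'ya, \emph{On sign variation and the absence of ``strong'' zeros of solutions of elliptic equations}, Math. USSR-Izv. \textbf{34} (1990), 337--353.

\bibitem{KLM} O.~Kuperman, Z.~Lin, and D.~Mangoubi, \emph{A vibrating clamped plate resembles a vibrating membrane at high frequency}, arXiv:2608.07872.

\bibitem{LSU} O.~A. Lady\v{z}enskaja, V.~A. Solonnikov, and N.~N. Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

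\bibitem{LZ} F.~Lin and Q.~S. Zhang, \emph{On ancient solutions of the heat equation}, Comm. Pure Appl. Math. \textbf{72} (2019), 2006--2028.

\bibitem{Nyman} B.~Nyman, \emph{On the one-dimensional translation group and semi-group in certain function spaces}, thesis, Uppsala, 1950.

\bibitem{Perelman} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SS} I.~Schnieders and G.~Sweers, \emph{A biharmonic converse to Krein--Rutman: a maximum principle near a positive eigenfunction}, Positivity \textbf{24} (2020), 677--710.

\bibitem{Sweers} G.~Sweers, \emph{When is the first eigenfunction for the clamped plate equation of fixed sign?}, Electron. J. Differ. Equ. Conf. \textbf{6} (2001), 285--296.

\bibitem{Szego} G.~Szeg\H{o}, \emph{On membranes and plates}, Proc. Nat. Acad. Sci. U.S.A. \textbf{36} (1950), 210--216.

\bibitem{Widder} D.~V. Widder, \emph{The role of the Appell transformation in the theory of heat conduction}, Trans. Amer. Math. Soc. \textbf{109} (1963), 121--134.

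\end{thebibliography}

\end{document}
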